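\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,mathtools,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[pdfborder={0 0 0}]{hyperref}

\providecommand{\R}{\mathbb{R}}
\providecommand{\C}{\mathbb{C}}
\providecommand{\Z}{\mathbb{Z}}
\providecommand{\N}{\mathbb{N}}
\providecommand{\Sp}{\mathbb{S}}
\providecommand{\hsd}{\mathscr{H}}
\providecommand{\exc}{\mathcal{E}}
\providecommand{\st}{\, :\ }
\DeclarePairedDelimiter\sk{\langle}{\rangle}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
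\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Equidistributed minimal surfaces in~the three-dimensional sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a sequence of closed, embedded minimal surfaces in the three-dimensional round sphere which becomes equidistributed.
Both the area and the curvature of the individual surfaces spread out uniformly, and their tangent planes converge to the standard contact structure.
The surfaces are lifts of least-area one-sided surfaces in lens spaces.
We determine their genus and the first two terms in the expansion of their area, and show that they are eventually chiral.
A variant of the construction yields equidistributed minimal hypersurfaces in $\Sp^5$, in $\Sp^7$ and in other manifolds with a circle symmetry.
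\end{abstract}

\section{Introduction}

The closed, embedded minimal surfaces in the round sphere $\Sp^3$ are classified only in genus zero and one, where Almgren \cite{Almgren} and Brendle \cite{Brendle} showed that the great sphere and the Clifford torus are the only examples.
Lawson \cite{Lawson} proved that every genus occurs.
Surfaces of fixed genus form a compact set \cite{ChoiSchoen}, so a basic question about the whole collection is what its members can look like when the genus is large.

Our picture of this regime comes from explicit constructions.
Plateau problems and reflections were used in \cite{Lawson,KPS,ChoeSoret}, gluing methods in \cite{KapouleasYang,Kapouleas,Wiygul,KapouleasWiygul}, equivariant min-max methods in \cite{PittsRubinstein,KetoverEquivariant,KetoverFlipping} and eigenvalue optimization in \cite{KKMS}.
Recently, Schulz and Wiygul \cite{SchulzWiygul} obtained a family modelled on the union of a great sphere and a Clifford torus.
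Wherever the shape of these examples is understood, they follow a configuration of pieces of classical minimal surfaces, which are doubled, stacked or joined along their intersections.

A different behaviour is suggested by the theorem of Marques, Neves and Song \cite{MNS}.
For a generic metric on a closed manifold of dimension between $3$ and $7$, they found closed, embedded minimal hypersurfaces which are equidistributed \emph{on average}: the sum of the first $j$ area measures, normalized to have unit mass, converges to the normalized volume.
The averaging is an essential feature of their argument, and Song and Zhou \cite{SongZhou} showed that individual hypersurfaces can concentrate along a stable one.
In the round sphere the averaged statement is trivial, because one may use a sequence of great spheres.
The substantial question is whether connected, embedded minimal surfaces can equidistribute \emph{individually}.
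This happens for linear subtori of a flat torus, but we know of no earlier example in any manifold of positive Ricci curvature.

In this article, we answer the question affirmatively for $\Sp^3$.
We regard $\Sp^3$ as a subset of $\C^2$ and denote by $X(z)=iz$ the Hopf vector field, whose orthogonal planes form the standard contact structure.
The group $\Z_{2k}$ acts freely on $\Sp^3$ by multiplication with powers of $e^{i\pi/k}$.
We write $\nu$ and $A$ for a unit normal and the second fundamental form of a surface, and $\hsd^m$ for the $m$-dimensional Hausdorff measure.

\begin{theorem}\label{thm:main}
For each $2\leq k\in\N$ there exists a closed, connected, embedded, $\Z_{2k}$-invariant minimal surface $\Sigma_k\subset\Sp^3$ with the following properties, where $C$ is an absolute constant.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{main-genus} The genus of $\Sigma_k$ is equal to $(k-1)^2$.
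\item\label{main-area} The area of $\Sigma_k$ is $2\pi k+\pi\log k+O(\log\log k)$ as $k\to\infty$.
\item\label{main-equi} The area is equidistributed. For every Lipschitz function $f$ on $\Sp^3$,
\[
\abs[\bigg]{\frac{1}{\hsd^2(\Sigma_k)}\int_{\Sigma_k}f-\frac{1}{2\pi^2}\int_{\Sp^3}f}
\leq \frac{C}{k}\bigl(\log k\,\sup\abs{f}+\Lip f\bigr).
\]
\item\label{main-contact} The tangent planes converge to the contact structure:
\[
\frac{1}{\hsd^2(\Sigma_k)}\int_{\Sigma_k}\bigl(1-\sk{\nu,X}^2\bigr)\leq\frac{C\log k}{k}.
\]
\item\label{main-curvature} The curvature is equidistributed. For every continuous function $f$ on $\Sp^3$,
\[
\lim_{k\to\infty}\frac{1}{8\pi k^2}\int_{\Sigma_k}f\abs{A}^2=\frac{1}{2\pi^2}\int_{\Sp^3}f.
\]
\item\label{main-chiral} If $k$ is sufficiently large, no orientation-reversing isometry of $\Sp^3$ preserves $\Sigma_k$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is proven in Section~\ref{sec:control}.
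The rate in \ref{main-equi} is optimal up to the logarithm (see Remark~\ref{rem:rate}).
By \ref{main-equi} and \ref{main-contact}, the normalized varifolds converge to the uniform measure carried by a plane field which is tangent to no surface at all.
Embeddedness and minimality therefore do not force the limit to be assembled from surfaces.
One should think of $\Sigma_k$ as a stack of nearly horizontal sheets, meeting a typical Hopf circle $2k$ times, which is threaded by $k$ evenly spread helicoidal columns.
Locally this resembles the parking garage structures of Traizet and Weber \cite{TraizetWeber}.
The columns compensate for the twisting of the contact planes.
We prove averaged versions of this description only; the pointwise version is Conjecture~\ref{conj:helicoids}.

The quotient $\Sigma_k/\Z_{2k}$ is a least-area one-sided surface in a lens space.
One-sided surfaces in lens spaces were studied by Bredon and Wood \cite{BredonWood} and by Rubinstein \cite{Rubinstein}, and their least-area representatives are provided by Meeks, Simon and Yau \cite{MSY}.
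The existence of $\Sigma_k$ and statement \ref{main-genus} are a direct combination of these results, and we claim no novelty for that step.
Lifting minimal surfaces from quotients of $\Sp^3$ is also the strategy of \cite{PittsRubinstein,KetoverFlipping}.
Our contribution is to determine the geometry of the minimizers.
The Hopf projection gives a lower bound for their area, and the zero set of a random polynomial shows that this bound is almost attained.
For \ref{main-area} and \ref{main-curvature} we adapt the vortex ball construction of Sandier \cite{Sandier} and Jerrard \cite{Jerrard}, with the curvature of the Hopf bundle in the role of the applied magnetic field in Ginzburg--Landau theory (cf.~\cite{SandierSerfaty}).

Without topological control, the mechanism works in much greater generality.

\begin{theorem}\label{thm:general}
Let $M$ be a closed, connected Riemannian manifold of dimension $3\leq n+1\leq7$ with an effective isometric action of $\R/2\pi\Z$, generated by the Killing field $X$.
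Suppose that the element of order two acts without fixed points.
Then for $k$ in an infinite subset of $\N$ there exist closed, embedded minimal hypersurfaces $\Sigma_k\subset M$ such that
\[
\lim_{k\to\infty}\frac{\pi}{k}\int_{\Sigma_k}\Phi(x,T_x\Sigma_k)=\int_M\frac{\Phi(x,X(x)^\perp)}{\abs{X(x)}}
\]
for every continuous function $\Phi$ on the bundle of tangent hyperplanes of $M$.
\end{theorem}

If $\abs{X}$ is constant, these hypersurfaces equidistribute, and if the Ricci curvature is positive, they are connected by Frankel's theorem \cite{Frankel}.
In particular, the round spheres $\Sp^5$ and $\Sp^7$ contain equidistributed sequences of connected, embedded minimal hypersurfaces.
Theorem~\ref{thm:general} is proven in Section~\ref{sec:general}.
It does not apply to spheres of even dimension, for which we leave the question open.

\section{Structure of one-sided surfaces in lens spaces}\label{sec:structure}

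In this section we collect the topological facts which we need.
They apply to arbitrary surfaces, minimal or not.
All surfaces are smooth and embedded, and $C$ and $c$ denote positive absolute constants which may change from line to line.

Let $B$ be the round $2$-sphere of radius $\frac12$, which has area $\pi$.
We abbreviate $\abs{U}\vcentcolon=\hsd^2(U)$ for $U\subset B$.
The Hopf map $\Sp^3\to B$ is a Riemannian submersion, and it descends to a Riemannian submersion
\[
\varpi\colon L_k\to B,\qquad L_k\vcentcolon=\Sp^3/\Z_{2k},
\]
whose fibres are closed geodesics of length $\ell\vcentcolon=\pi/k$.
The manifold $L_k$ is the lens space $L(2k,1)$, and its injectivity radius is $\ell/2$.
The field $X$ and the $1$-form $\eta\vcentcolon=\sk{X,\cdot}$ descend to $L_k$.
We orient $B$ so that its area form $\omega$ satisfies
\begin{equation}\label{eqn:deta}
d\eta=2\varpi^*\omega.
\end{equation}
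On a surface $F\subset L_k$ we set $u\vcentcolon=\abs{\sk{\nu,X}}$.
This function is the Jacobian of $\varpi|_F$, and the restriction of $\eta$ to $F$ has norm $\sqrt{1-u^2}$.

\begin{lemma}\label{lem:fibres}
A closed, connected surface $F\subset L_k$ is one-sided if and only if its class in $H_2(L_k;\Z_2)$ is nonzero.
In this case $F$ meets every fibre of $\varpi$.
\end{lemma}

\begin{proof}
A two-sided surface is orientable, and its class vanishes because $H_2(L_k;\Z)=0$.
A one-sided surface is met transversally in exactly one point by some loop, so its class is nonzero.
Since any fibre generates $H_1(L_k;\Z)$, the intersection number modulo $2$ of $F$ with a fibre is then nonzero as well.
\end{proof}

\begin{definition}
The \emph{excess} of a closed, connected, one-sided surface $F\subset L_k$ is the measure on $B$ given by
$\exc(U)\vcentcolon=\hsd^2\bigl(F\cap\varpi^{-1}(U)\bigr)-\abs{U}$.
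\end{definition}

Let $m(p)$ be the number of points of $F$ on the fibre over $p$.
The area formula gives
\begin{equation}\label{eqn:excess}
\exc(U)=\int_{F\cap\varpi^{-1}(U)}(1-u)+\int_U(m-1),
\end{equation}
and both terms are nonnegative by Lemma~\ref{lem:fibres}.
In particular $\hsd^2(F)\geq\pi$.

\begin{theorem}[Bredon--Wood \cite{BredonWood}]\label{thm:BW}
For every $j\in\N$, every closed, connected, one-sided surface in $L(2j,1)$ has Euler characteristic at most $2-j$.
\end{theorem}

We shall also use this inequality locally, in the following form.

\begin{lemma}[Degree]\label{lem:degree}
Let $D\subset B$ be a closed disc and let $F'$ be a compact, connected surface, properly embedded in the solid torus $\varpi^{-1}(D)$.
Suppose that its boundary $\gamma$ is a section of $\varpi$ over $\partial D$, oriented like $\partial D$.
Then there is an integer $d$ such that
\[
\int_\gamma\eta=2\abs{D}-2\ell d
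\qquad\text{and}\qquad
\chi(F')\leq1-\abs{d}.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the boundary of a smooth section over $D$, which is a meridian of the solid torus, and let $\phi$ be a fibre over a point of $\partial D$.
On the boundary torus, $\gamma$ is homologous to $\mu+j\phi$ for some $j\in\Z$.
By \eqref{eqn:deta}, $\eta$ is closed on this torus and $\int_\mu\eta=2\abs{D}$.
Hence $\int_\gamma\eta=2\abs{D}+j\ell$.
Since $\gamma$ bounds $F'$, it vanishes in $H_1(\varpi^{-1}(D);\Z_2)$, so $j=-2d$ is even.

The inequality is trivial if $d=0$.
Otherwise we attach a second solid torus with meridian $\gamma$.
The result is diffeomorphic to $L(2\abs{d},1)$.
Capping $F'$ with a meridian disc yields a closed, connected surface which meets the core of the new solid torus exactly once and is therefore one-sided.
Theorem~\ref{thm:BW} implies $\chi(F')+1\leq2-\abs{d}$.
\end{proof}

\section{Construction of competitors}\label{sec:competitors}

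Let $\mathcal{S}_k$ be the set of closed, connected, one-sided surfaces in $L_k$ with Euler characteristic $2-k$.
This section provides a member of $\mathcal{S}_k$ whose area barely exceeds $\pi$.
We find it by averaging over Kostlan's ensemble of random polynomials (cf.~\cite{EdelmanKostlan}).

\begin{lemma}\label{lem:competitor}
For every $2\leq k\in\N$ there exists $F\in\mathcal{S}_k$ such that
\[
2k\,\hsd^2(F)\leq2\pi k+\pi\sqrt{\tfrac{k}{k-1}}\,\log(4k).
\]
\end{lemma}

\begin{proof}
Let $P$ be a homogeneous complex polynomial of degree $k$ on $\C^2$ without repeated factors and set
\[
Y_P\vcentcolon=\{z\in\Sp^3\st\operatorname{Re}P(z)=0\}.
\]
The zero set of $P$ in $\Sp^3$ consists of $k$ Hopf circles, along which the differential of $P|_{\Sp^3}$ is surjective.
At all other points of $Y_P$ we have $X(\operatorname{Re}P)=-k\operatorname{Im}P\neq0$.
Thus $Y_P$ is a smooth surface.
It is $\Z_{2k}$-invariant because $P(e^{i\pi/k}z)=-P(z)$.

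Every Hopf circle on which $P$ does not vanish meets $Y_P$ in a single $\Z_{2k}$-orbit.
Hence $F_P\vcentcolon=Y_P/\Z_{2k}$ is the union of $k$ fibres and a section over the complement of $k$ points in $B$.
It follows that $F_P$ is connected with $\chi(F_P)=2-k$.
As it meets a typical fibre transversally in one point, Lemma~\ref{lem:fibres} gives $F_P\in\mathcal{S}_k$.

Up to the $k$ circles, the level sets of $\arg P$, regarded as a map to $\R/\pi\Z$, are rotated copies of $Y_P$.
The coarea formula therefore yields
\begin{equation}\label{eqn:coarea}
\hsd^2(Y_P)=\frac1\pi\int_{\Sp^3}\abs{\nabla\arg P}.
\end{equation}
Now let
\[
P(z)=\sum_{j=0}^k a_j\binom{k}{j}^{1/2}z_1^{k-j}z_2^j,
\]
where $a_0,\ldots,a_k$ are independent standard complex Gaussian variables.
Almost surely $P$ has no repeated factor.
Its covariance is $(z_1\bar w_1+z_2\bar w_2)^k$, so its law is invariant under $\mathrm{U}(2)$, and the expectation of the integrand in \eqref{eqn:coarea} may be computed at $z=(1,0)$.
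There $dP/P=k\,dz_1+\sqrt{k}\,(a_1/a_0)\,dz_2$, and $dz_1$ is purely imaginary on the tangent space of $\Sp^3$.
Consequently
\[
\abs{\nabla\arg P}^2=k^2+kT,\qquad T\vcentcolon=\abs{a_1/a_0}^2.
\]
The variable $T$ is a quotient of two independent exponential variables and exceeds $t\geq0$ with probability $1/(1+t)$.
Setting $b\vcentcolon=\sqrt{(k-1)/k}$ and substituting $y=\sqrt{1+t/k}$, we obtain
\begin{align*}
\mathbb{E}\,\hsd^2(Y_P)=2\pi\,\mathbb{E}\sqrt{k^2+kT}
&=2\pi k+\pi\int_0^\infty\frac{dt}{(1+t)\sqrt{1+t/k}}\\
&=2\pi k+2\pi\int_1^\infty\frac{dy}{y^2-b^2}
=2\pi k+\frac{\pi}{b}\log\bigl(k(1+b)^2\bigr).
\end{align*}
Some polynomial without repeated factors does at least as well as the average, and $b<1$.
\end{proof}

\section{Area minimization}\label{sec:existence}

We use the following result, which is \cite[Theorem~1 and Remark~3.27]{MSY}.

\begin{theorem}[Meeks--Simon--Yau]\label{thm:MSY}
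Let $F^i$ be closed surfaces of bounded topology in a closed Riemannian $3$-manifold, with areas converging to a positive number.
Suppose that the area of $F^i$ exceeds the infimum over its isotopy class by an amount tending to zero.
Then a subsequence converges in the sense of varifolds to $\sum_jn_jG_j$, where the $G_j$ are finitely many disjoint, closed, connected minimal surfaces and $n_j\in\N$.

Moreover, for large $i$ one can compress $F^i$ along finitely many discs and discard components whose total area tends to zero, so that each remaining component is isotopic either to some $G_j$ or to a boundary component of a tubular neighbourhood of some $G_j$.
\end{theorem}

\begin{proposition}\label{prop:minimizer}
For every $2\leq k\in\N$ the class $\mathcal{S}_k$ contains a surface $F_k$ of least area.
It is minimal and satisfies $\abs{A}\leq Ck$.
\end{proposition}

\begin{proof}
The class $\mathcal{S}_k$ is nonempty and closed under isotopy, and its members have area at least $\pi$.
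Thus Theorem~\ref{thm:MSY} applies to a minimizing sequence $F^i$.

Compressions preserve the homology class modulo $2$, so the compressed surface has a one-sided component by Lemma~\ref{lem:fibres}.
This component has area at least $\pi$ and is not discarded.
Boundaries of tubular neighbourhoods are two-sided, so it is isotopic to one of the surfaces $G_j$, which we call $F_k$.
When a connected surface is compressed, no resulting component has smaller Euler characteristic than the original surface.
Therefore $\chi(F_k)\geq2-k$, and equality holds by Theorem~\ref{thm:BW}.
Hence $F_k\in\mathcal{S}_k$.
Its area is at most the mass of the varifold limit, which is the infimum over $\mathcal{S}_k$.

Any open ball of radius $\ell/2$ in $L_k$ is isometric to a ball in $\Sp^3$.
Inside such a ball $F_k$ is two-sided, and it is stable because it minimizes area in its isotopy class.
Schoen's curvature estimate \cite{Schoen} gives $\abs{A}\leq C/\ell$ at the centre.
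\end{proof}

From now on we fix such a minimizer $F_k$, denote its excess by $\exc$, and let $\Sigma_k\subset\Sp^3$ be its preimage.
Lemma~\ref{lem:competitor} implies
\begin{equation}\label{eqn:upper}
\hsd^2(\Sigma_k)=2k\bigl(\pi+\exc(B)\bigr)\leq2\pi k+\pi\log k+C,
\qquad\text{so that}\qquad
\exc(B)\leq\frac{C\log k}{k}.
\end{equation}

\section{Topological and geometric control}\label{sec:control}

We now prove Theorem~\ref{thm:main}.
Section~\ref{subsec:genus} treats the statements which follow directly from \eqref{eqn:upper}.
In Section~\ref{subsec:vortices} we locate the places where $F_k$ fails to be a section.
This leads to the lower area bound in Section~\ref{subsec:lower} and to the distribution of curvature in Section~\ref{subsec:curvature}.
Section~\ref{subsec:distinct} compares $\Sigma_k$ with earlier examples.

\subsection{Genus and distribution of area}\label{subsec:genus}

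\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{main-genus},\,\ref{main-equi},\,\ref{main-contact}]
The surface $\Sigma_k$ is closed, embedded, minimal and $\Z_{2k}$-invariant.
It is connected by Frankel's theorem \cite{Frankel}, and orientable because it is embedded in $\Sp^3$.
Since $\chi(\Sigma_k)=2k(2-k)$, its genus is $(k-1)^2$.

Given a Lipschitz function $f$, let $f_k$ be its average over the $\Z_{2k}$-orbits and let $\bar f$ be its average over the Hopf circles, which we also regard as a function on $B$.
The functions $f$ and $f_k$ have the same integral over $\Sigma_k$, and $\abs{f_k-\bar f}\leq\ell\Lip f$.
By the definition of the excess,
\[
\frac{1}{\hsd^2(\Sigma_k)}\int_{\Sigma_k}\bar f=\frac{1}{\pi+\exc(B)}\Bigl(\int_B\bar f+\int_B\bar f\,d\exc\Bigr).
\]
This differs by at most $\frac2\pi\exc(B)\sup\abs{f}$ from the mean of $\bar f$ over $B$, which equals the mean of $f$ over $\Sp^3$.
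Together with \eqref{eqn:upper} this proves \ref{main-equi}.
Statement \ref{main-contact} follows from $1-u^2\leq2(1-u)$, \eqref{eqn:excess} and \eqref{eqn:upper}.
\end{proof}

\begin{remark}\label{rem:rate}
The $t$-neighbourhood of a closed minimal surface $\Sigma\subset\Sp^3$ has volume at most $2t\,\hsd^2(\Sigma)$.
Hence the $1$-Lipschitz function $\dist(\cdot,\Sigma)$, which vanishes on $\Sigma$, has mean at least $c/\hsd^2(\Sigma)$ over $\Sp^3$.
No minimal surface of area comparable to $k$ can therefore satisfy \ref{main-equi} with an error of order smaller than $1/k$.
\end{remark}

\subsection{Vortices}\label{subsec:vortices}

Let $D(p,r)\subset B$ denote the closed disc with centre $p$ and radius $r$.
We call $p\in B$ \emph{regular} if the fibre over $p$ meets $F_k$ in exactly one point and $u>\frac12$ at that point.
Let $Z\subset B$ be the set of all other points.
It is closed, and $F_k$ is a smooth section of $\varpi$ over $B\setminus Z$.

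\begin{lemma}\label{lem:quantum}
Every $p\in Z$ satisfies $\exc\bigl(D(p,1/k)\bigr)\geq c/k^2$.
\end{lemma}

\begin{proof}
By the curvature bound in Proposition~\ref{prop:minimizer}, there is $0<c_0<1$ such that every intrinsic disc of radius $c_0/k$ in $F_k$ is, in normal coordinates, a graph of small slope over its central tangent plane, and $u$ varies by at most $\frac18$ on it.

If the fibre over $p$ contains a point of $F_k$ with $u\leq\frac12$, the disc around that point contributes at least $c/k^2$ to the first term in \eqref{eqn:excess}.
Otherwise the fibre contains two points of $F_k$ with $u>\frac12$.
Each lies on a local section over $D(p,c/k)$ which is contained in $F_k$ and transverse to the fibres.
Since $F_k$ is embedded, the set where the two sections agree is open and closed, and hence empty.
Thus $m\geq2$ on $D(p,c/k)$, and the claim follows from the second term in \eqref{eqn:excess}.
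\end{proof}

Let $D\subset B$ be a closed disc with $\partial D\cap Z=\emptyset$.
Then $F_k\cap\varpi^{-1}(D)$ is bounded by a single section $\gamma_D$ over $\partial D$, and it is connected because $F_k$ is.
Lemma~\ref{lem:degree} defines an integer $d(D)$ with
\begin{equation}\label{eqn:holonomy}
\int_{\gamma_D}\eta=2\abs{D}-2\ell\,d(D).
\end{equation}
If $Z\cap D$ is covered by the interiors of finitely many disjoint closed discs $D_i$ in the interior of $D$, then Stokes' theorem and \eqref{eqn:deta}, applied to the section over $D\setminus\bigcup_iD_i$, give
\begin{equation}\label{eqn:additive}
d(D)=\sum_id(D_i).
\end{equation}

For the rest of Section~\ref{sec:control} we assume that $k$ is large and set
\[
\lambda\vcentcolon=\log k,\qquad s\vcentcolon=\lambda^3k^{-1/2},\qquad T\vcentcolon=\lambda^{-11}k^{1/2}.
\]
Let $\sigma$ be the area of a disc of radius $s$ in $B$, so that $k\sigma$ is comparable to $\lambda^6$.
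We call $p\in B$ \emph{good} if
\[
\exc\bigl(D(p,s)\bigr)\leq\lambda^2\sigma/k.
\]
Fubini's theorem gives
\begin{equation}\label{eqn:fubini}
\int_B\exc\bigl(D(p,s)\bigr)\,dp=\sigma\,\exc(B).
\end{equation}
In view of \eqref{eqn:upper}, the points which are not good form a set of measure at most $C/\lambda$.

\begin{lemma}[Vortex balls]\label{lem:balls}
For every good point $p$ there exist a closed disc $D_*\subset D(p,s)$ with $\partial D_*\cap Z=\emptyset$ and finite families $\mathcal{D}_t$, for $1\leq t\leq T$, of disjoint closed discs in the interior of $D_*$ with the following properties.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item\label{balls-cover} The interiors of the discs in $\mathcal{D}_t$ cover $Z\cap D_*$, and their radii lie between $\lambda/k$ and $\lambda^{-1}k^{-1/2}$.
\item\label{balls-growth} The union of $\mathcal{D}_t$ increases with $t$. Except at finitely many times, each disc has a locally constant centre and its radius $\varrho$ satisfies $d\varrho/\varrho=dt/t$.
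\item\label{balls-degree} $d(D_*)=\bigl(1+O(1/\lambda)\bigr)k\sigma/\pi$.
\item\label{balls-curvature} The geodesic curvature $\kappa$ of $\gamma_{D_*}$ in $F_k$ satisfies
\[
\int_{\gamma_{D_*}}\abs{\kappa}\leq C\bigl(1+\sqrt{\lambda\alpha}\bigr),
\qquad\text{where}\quad
\alpha\vcentcolon=\int_{F_k\cap\varpi^{-1}(D(p,s))}\abs{A}^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal subset of $Z\cap D(p,s-1/k)$ with mutual distances greater than $2/k$.
Since $p$ is good, Lemma~\ref{lem:quantum} shows that it has at most $C\lambda^2k\sigma\leq C\lambda^8$ elements.
The open discs of radius $\lambda/k$ around these points cover $Z\cap D(p,s-1/k)$.

We apply the procedure of \cite{Sandier,Jerrard} to their closures.
Two intersecting discs are contained in a disc whose radius is the sum of theirs, and we merge them in this way until the family is disjoint.
This defines the family at time $t=1$.
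We then let all radii grow proportionally to $t$, merging again whenever two discs touch.
The sum of the radii is proportional to $t$, so at time $T$ it is at most
\[
C\lambda^9k^{-1}T\leq\lambda^{-1}k^{-1/2}.
\]

Consider the interval $I\vcentcolon=[(1-2/\lambda)s,(1-1/\lambda)s]$, which has length $s/\lambda$.
The radii $r\in I$ for which $\partial D(p,r)$ meets one of the final discs form a set of measure at most $2\lambda^{-1}k^{-1/2}$, which is less than a quarter of the length of $I$.
Let $\rho\vcentcolon=\dist(p,\varpi(\cdot))$ and $F_I\vcentcolon=F_k\cap\rho^{-1}(I)$.
As $p$ is good,
\[
\hsd^2(F_I)\leq\frac{Cs^2}{\lambda}+\frac{\lambda^2\sigma}{k}\leq\frac{Cs^2}{\lambda}.
\]
We write $\gamma_r\vcentcolon=F_k\cap\rho^{-1}(r)$, which is a smooth curve for almost every $r$.
The gradient of $\rho$ along $F_k$ has norm at most $1$.
The coarea formula, the Cauchy--Schwarz inequality and \eqref{eqn:excess} imply
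\[
\int_I\int_{\gamma_r}\abs{\eta}\,dr
\leq\int_{F_I}\sqrt{1-u^2}
\leq\Bigl(2\exc\bigl(D(p,s)\bigr)\hsd^2(F_I)\Bigr)^{1/2}
\leq Cs^2\lambda^{1/2}k^{-1/2},
\]
where $\abs{\eta}$ is the norm of the restriction of $\eta$ to $F_k$.
The geodesic curvature of a level curve, multiplied by the norm of the gradient, is bounded by the norm of the Hessian.
On $F_I$ the intrinsic Hessian of $\rho$ has norm at most $C(1/s+\abs{A})$.
Hence
\[
\int_I\int_{\gamma_r}\abs{\kappa}\,dr
\leq C\int_{F_I}\Bigl(\frac1s+\abs{A}\Bigr)
\leq\frac{Cs}{\lambda}\bigl(1+\sqrt{\lambda\alpha}\bigr).
\]
By Chebyshev's inequality we can choose $r\in I$ such that $\partial D(p,r)$ avoids the final discs and both inner integrals are at most four times their mean over $I$.
Set $D_*\vcentcolon=D(p,r)$, and let $\mathcal{D}_t$ consist of those discs at time $t$ which lie inside $D_*$.
All other discs are disjoint from $D_*$.
Statements \ref{balls-cover}, \ref{balls-growth} and \ref{balls-curvature} follow.
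Finally,
\[
\abs[\Big]{\int_{\gamma_{D_*}}\eta}\leq Cs\lambda^{3/2}k^{-1/2}=Cs^2\lambda^{-3/2}
\qquad\text{and}\qquad
\abs{D_*}=\bigl(1+O(1/\lambda)\bigr)\sigma,
\]
so \eqref{eqn:holonomy} gives \ref{balls-degree}.
\end{proof}

\subsection{Area lower bound}\label{subsec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{main-area}]
The upper bound is \eqref{eqn:upper}.
For the lower bound, let $p$ be good and let $D\in\mathcal{D}_t$ be a disc from Lemma~\ref{lem:balls} with radius $\varrho$ and circumference $L\leq2\pi\varrho$.
By \ref{balls-cover} we have $\abs{D}\leq\pi\varrho^2\leq\ell/\lambda^2$.
Therefore \eqref{eqn:holonomy} implies
\[
\abs[\Big]{\int_{\gamma_D}\eta}\geq\abs{d(D)}\,h,\qquad h\vcentcolon=2\ell(1-\lambda^{-2}).
\]
Splitting the velocity of $\gamma_D$ into its horizontal and vertical parts, we see that $\gamma_D$ has length at least $(L^2+d(D)^2h^2)^{1/2}$.
The function $x\mapsto\sqrt{L^2+x^2}-L$ is convex and vanishes at $0$.
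Using this and $\varrho\geq\lambda/k$, we obtain
\begin{equation}\label{eqn:circle}
\hsd^1(\gamma_D)-L
\geq\abs{d(D)}\bigl(\sqrt{L^2+h^2}-L\bigr)
\geq\frac{\abs{d(D)}\,h^2}{2L+h}
\geq\Bigl(1-\frac C\lambda\Bigr)\frac{\pi\abs{d(D)}}{k^2\varrho}.
\end{equation}

By the coarea formula, the excess of an annulus swept out by a growing disc is at least the integral of the left-hand side of \eqref{eqn:circle} with respect to $\varrho$.
The annuli swept out between consecutive merging times have pairwise disjoint interiors and lie in $D(p,s)$.
Moreover, $\sum_{D\in\mathcal{D}_t}\abs{d(D)}\geq d(D_*)$ for all $t$ by \eqref{eqn:additive}.
Statements \ref{balls-growth} and \ref{balls-degree} of Lemma~\ref{lem:balls} now give
\[
\exc\bigl(D(p,s)\bigr)
\geq\Bigl(1-\frac C\lambda\Bigr)\frac{\pi}{k^2}\,d(D_*)\log T
\geq\frac{\sigma}{2k}\bigl(\lambda-C\log\lambda\bigr).
\]
The resulting lower bound holds trivially at points which are not good.
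Integrating it over $p\in B$ and using \eqref{eqn:fubini}, we conclude that $2k\,\exc(B)\geq\pi(\lambda-C\log\lambda)$, as claimed.
\end{proof}

\subsection{Distribution of curvature}\label{subsec:curvature}

Every region of $B$ must carry enough topology to compensate for the twisting of the contact planes above it.
Since $F_k$ has the least topology allowed by Theorem~\ref{thm:BW}, none is left over.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{main-curvature}]
Let $\mu_k$ be the push-forward to $B$ of the measure $\frac{1}{4k}\abs{A}^2\,d\hsd^2$ on $F_k$.
The Gauss curvature of $F_k$ is $K=1-\frac12\abs{A}^2$, so the Gauss--Bonnet theorem gives
\begin{equation}\label{eqn:total}
\mu_k(B)=\frac{2\hsd^2(F_k)+4\pi(k-2)}{4k}=\pi+O(1/k).
\end{equation}
Let $p$ be good, let $D_*$ and $\alpha=4k\,\mu_k(D(p,s))$ be as in Lemma~\ref{lem:balls}, and set $F_*\vcentcolon=F_k\cap\varpi^{-1}(D_*)$.
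By Lemma~\ref{lem:degree} we have $\chi(F_*)\leq1-d(D_*)$.
The Gauss--Bonnet theorem on $F_*$ and Lemma~\ref{lem:balls}\,\ref{balls-curvature} yield
\[
\alpha\geq-2\int_{F_*}K
\geq4\pi\bigl(d(D_*)-1\bigr)-C\bigl(1+\sqrt{\lambda\alpha}\bigr).
\]
By Lemma~\ref{lem:balls}\,\ref{balls-degree} the degree $d(D_*)$ is comparable to $\lambda^6$, and we deduce that
\[
\alpha\geq(1-C/\lambda)\,4k\sigma.
\]

In other words, the nonnegative function $w_k(p)\vcentcolon=\mu_k(D(p,s))/\sigma$ is at least $1-C/\lambda$ outside a set of measure at most $C/\lambda$.
Its integral over $B$ is $\mu_k(B)$, so \eqref{eqn:total} implies that $w_k\to1$ in $L^1(B)$.
Since $s\to0$, the measures $\mu_k$ converge weakly to the area measure of $B$.

Finally, the measure $\abs{A}^2\,d\hsd^2$ on $\Sigma_k$ is $\Z_{2k}$-invariant and its push-forward to $B$ is $8k^2\mu_k$.
As in Section~\ref{subsec:genus}, we may replace a continuous function $f$ by its average $\bar f$ over the Hopf circles, at the cost of a relative error which tends to zero.
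Hence
\[
\lim_{k\to\infty}\frac{1}{8\pi k^2}\int_{\Sigma_k}f\abs{A}^2
=\lim_{k\to\infty}\frac1\pi\int_B\bar f\,d\mu_k
=\frac1\pi\int_B\bar f
=\frac{1}{2\pi^2}\int_{\Sp^3}f.\qedhere
\]
\end{proof}

\begin{conjecture}\label{conj:helicoids}
For large $k$ the set $\{u=0\}\subset\Sigma_k$ consists of exactly $k$ closed curves, each close to a Hopf circle.
After rescaling by the factor $k$ around any point of these curves, $\Sigma_k$ converges subsequentially to a helicoid.
Moreover, $\hsd^2(\Sigma_k)-2\pi k-\pi\log k$ has a limit as $k\to\infty$.
\end{conjecture}

The helicoid is the natural local model in view of the work of Ros \cite{Ros} on least-area surfaces in quotients of $\R^3$.
The analogy with Ginzburg--Landau vortices suggests that the $k$ columns nearly minimize the logarithmic energy of $k$ points on $B$.

\subsection{Distinctness}\label{subsec:distinct}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{main-chiral}]
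Suppose that for infinitely many $k$ there is an orientation-reversing isometry preserving $\Sigma_k$.
A subsequence of these isometries converges to an orientation-reversing isometry $\Psi$, which preserves the limit of the normalized varifolds.
By \ref{main-equi} and \ref{main-contact}, the support of this limit in the Grassmann bundle is the plane field $\ker\eta$.
Hence $\Psi^*\eta=\pm\eta$, and $\Psi$ preserves the volume form $\eta\wedge d\eta$.
This is a contradiction.
\end{proof}

\begin{corollary}
For all sufficiently large $k$, the surface $\Sigma_k$ is not congruent to any surface with a great sphere of symmetry.
In particular, it is not congruent to any of the Lawson surfaces $\xi_{m,l}$ \cite{Lawson}, nor to any of the surfaces constructed in \cite{KPS,KapouleasYang,Kapouleas,Wiygul,KKMS,SchulzWiygul}.
\end{corollary}

\begin{proof}
Reflection through a great sphere reverses orientation, and all the listed surfaces have such a symmetry.
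\end{proof}

\begin{remark}
The surface $\Sigma_2$ is a Clifford torus by \cite{Brendle}.
In general $\Sigma_k$ has the same genus as $\xi_{k-1,k-1}$.
We do not know the first value of $k$ for which the two are distinct, nor whether the minimizer $F_k$ is unique up to congruence.
\end{remark}

\section{Manifolds with circle symmetry}\label{sec:general}

Let $M$ and $X$ be as in Theorem~\ref{thm:general}.
We write $t\cdot x$ for the action of $t\in\R/2\pi\Z$ on $x\in M$.
No stabilizer contains the element of order two, so all stabilizers are finite of odd order and $X$ vanishes nowhere.
By compactness only finitely many orders occur.
We consider only those $k\in\N$ which are coprime to all of them, which includes the powers of $2$.
For such $k$ the isometry $\tau(x)\vcentcolon=\frac\pi k\cdot x$ generates a free action of $\Z_{2k}$.

Let $\mathcal{C}_k$ be the class of sets $E\subset M$ of finite perimeter for which $\tau(E)$ agrees with $M\setminus E$ up to a null set.
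The next lemma replaces Lemma~\ref{lem:competitor}.

\begin{lemma}\label{lem:general-upper}
The classes $\mathcal{C}_k$ are nonempty, and
\[
\limsup_{k\to\infty}\ \frac{\pi}{k}\inf_{E\in\mathcal{C}_k}\Per(E)\leq\int_M\frac{1}{\abs{X}}.
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$.
Given $p\in M$, let $\Omega$ be a small open ball around the origin in $X(p)^\perp\subset T_pM$.
By the slice theorem, the map $(t,v)\mapsto t\cdot\exp_p(v)$ is a finite covering from $(\R/2\pi\Z)\times\Omega$ onto an invariant neighbourhood $U_p$ of $p$.
Its deck group is the stabilizer of $p$, which acts faithfully and linearly on $\Omega$ because the action is effective.

Restricting $v$ to the interior of a Dirichlet fundamental domain for this linear action, we obtain a diffeomorphism onto an invariant open set $U_p'$.
This set is dense in $U_p$ and satisfies $\hsd^n(\partial U_p')<\infty$.
The coordinate $t$ defines a smooth map $\theta_p\colon U_p'\to\R/2\pi\Z$ with $\theta_p(t\cdot x)=\theta_p(x)+t$.
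Along $v=0$ the gradient of this coordinate is $X/\abs{X}^2$.
If $\Omega$ is small enough, we therefore have $\abs{\nabla\theta_p}\leq(1+\varepsilon)/\abs{X}$ on $U_p'$.

Cover $M$ by finitely many neighbourhoods $U_{p_1},\ldots,U_{p_N}$ and set $Y\vcentcolon=\bigcup_i\partial U_{p_i}'$.
For $x\notin Y$ let $\theta(x)\vcentcolon=\theta_{p_i}(x)$, where $i$ is the first index with $x\in U_{p_i}'$.
The map $\theta$ is smooth and equivariant on $M\setminus Y$, and neither $\theta$ nor $Y$ depends on $k$.
For each $\varphi\in\R$ the set
\[
E_\varphi\vcentcolon=\{x\in M\setminus Y\st\cos(k\theta(x)+\varphi)>0\}
\]
is mapped by $\tau$ to its complement, up to a null set.
Its boundary lies in the union of $Y$ and the set where $\cos(k\theta+\varphi)=0$.
By the coarea formula, the $\hsd^n$-measure of the latter set has mean $\frac k\pi\int_M\abs{\nabla\theta}$ over $\varphi\in[0,\pi]$.
Hence for some $\varphi$ we have $E_\varphi\in\mathcal{C}_k$ and
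\[
\frac\pi k\Per(E_\varphi)\leq(1+\varepsilon)\int_M\frac{1}{\abs{X}}+\frac\pi k\hsd^n(Y).
\]
The claim follows by letting first $k\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The defining condition of $\mathcal{C}_k$ is closed under convergence in $L^1$.
By compactness and lower semicontinuity, $\mathcal{C}_k$ contains a set $E_k$ of least perimeter.

Let $U$ be a ball whose images under $\tau^0,\ldots,\tau^{2k-1}$ are pairwise disjoint.
Any compactly supported modification of $E_k$ in $U$ can be copied to these images, taking complements for the odd powers.
This produces a member of $\mathcal{C}_k$ and multiplies the change in perimeter by $2k$.
Thus $E_k$ minimizes perimeter in $U$.
Since $n+1\leq7$, the regularity theory for perimeter minimizers \cite[\S\,37]{Simon} shows that $E_k$ may be taken to be open with boundary a smooth, closed, embedded minimal hypersurface $\Sigma_k$.
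The map $\tau$ preserves $\Sigma_k$ and exchanges the two open sets into which it divides $M$.

For $x\notin\Sigma_k$, the orbit segment from $\tau^{-1}(x)$ to $x$ joins these two sets and therefore meets $\Sigma_k$.
Hence the map
\[
[0,\pi/k]\times\Sigma_k\to M,\qquad(t,y)\mapsto t\cdot y,
\]
is surjective.
Its Jacobian is $\abs{\sk{X,\nu}}(y)$.
Setting $u\vcentcolon=\abs{\sk{X,\nu}}/\abs{X}\leq1$, we obtain from the area formula
\begin{equation}\label{eqn:general-lower}
\frac\pi k\int_{\Sigma_k}\psi\geq\frac\pi k\int_{\Sigma_k}\psi u\geq\int_M\frac{\psi}{\abs{X}}
\end{equation}
for every continuous function $\psi\geq0$ which is invariant under the circle action.

By Lemma~\ref{lem:general-upper}, both inequalities in \eqref{eqn:general-lower} become equalities in the limit when $\psi=1$.
Let $V$ be any subsequential limit of the varifolds $\frac\pi k\Sigma_k$.
The first equality shows that $V$ is concentrated on the hyperplanes $X^\perp$.
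Applying \eqref{eqn:general-lower} to $\psi$ and to $\max\psi-\psi$, we see that the weight measure of $V$ agrees with $\abs{X}^{-1}d\hsd^{n+1}$ on invariant functions.
Both measures are invariant under the whole circle, the former because $\Sigma_k$ is $\Z_{2k}$-invariant and $k\to\infty$.
Hence they coincide.
This determines $V$, so the full sequence converges.
\end{proof}

\begin{remark}
In $\Sp^3$, Theorem~\ref{thm:general} applies to $X(z)=(iaz_1,ibz_2)$ whenever $a$ and $b$ are odd and coprime.
A diagonal argument extends the conclusion to all real $a,b>0$: the varifold with tangent planes $X^\perp$ and density proportional to $(a^2\abs{z_1}^2+b^2\abs{z_2}^2)^{-1/2}$ is a limit of normalized, closed, embedded minimal surfaces.
The contact structure in Theorem~\ref{thm:main} is the member of this continuous family with constant density.
\end{remark}

\end{document}
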